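# Compactness of Hecke operators on moduli of parabolic bundles, and the analytic Langlands correspondence for $PGL_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke operators on square-integrable half-densities on the moduli space of parabolic $G$-bundles are compact, as conjectured by Etingof, Frenkel and Kazhdan. We also prove the Braverman–Kazhdan conjecture that Schwartz half-densities are square integrable. Both results hold for every split simple group, every hyperbolic pointed curve and every local field of characteristic zero. For $PGL_n$ over $\mathbb C$ we show that the Hecke operators have no common kernel and that, without marked points, the spectrum of the quantum Hitchin system is exactly the set of opers with real monodromy.

## 1. Introduction

Takhtajan and Zograf [TZ] computed the curvature of the canonical bundle of the moduli space of parabolic bundles, viewing it as a determinant of cohomology. The same line bundle underlies quantization: its half-densities form the Hilbert space of the quantum Hitchin system. The main questions about this space, posed in [T, EFK1, EFK2], are whether its spectrum is discrete and what the spectrum is. We address them using the determinant description, though not the curvature formula.

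Let $F$ be a local field of characteristic zero with its normalized absolute value, so $|z|=z\bar z$ on $\mathbb C$. Let $G$ be a split connected simple group. Let $X$ be a smooth, projective, geometrically connected curve of genus $g$, and $S\subset X$ a reduced divisor with
$$c:=2g-2+\deg S>0.$$
Let $\mathcal B$ be the stack of $G$-bundles with Borel reductions ("flags") along $S$, rigidified by the centre of $G$. As in [EFK2, §1.1], its regularly stable locus $\mathcal B^\circ$ is a smooth variety, open and dense in $\mathcal B$. Let $\mathcal H$ be the Hilbert space of square-integrable half-densities on $\mathcal B^\circ(F)$.

A dominant coweight $\lambda\ne0$ and a point $x\in(X\setminus S)(F)$ define a Hecke integral $H_\lambda(x)$, recalled in §2. The *Compactness Conjecture* [EFK2, Conj. 1.2] asserts that:

1. the $H_\lambda(x)$ extend to commuting compact normal operators on $\mathcal H$;
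2. $H_\lambda(x)^*=H_{\lambda^*}(x)$, where $\lambda^*=-w_0\lambda$;
3. their common kernel is zero.

### Previous results

The conjecture was proved for $PGL_2$ on $\mathbb P^1$ in [EFK3]. Klyuev [Kl] treated $PGL_2(\mathbb C)$ in genus one. For $PGL_2(\mathbb C)$ in genus zero, Ambrosino and Teschner [AT] constructed eigenfunctions from real opers.

Braverman and Kazhdan conjectured that Schwartz half-densities on the stack are square integrable [BK2, Conj. 3.5(3)]. Convergence on the very stable locus is known for rank 2 bundles [BKP]. Square integrability is known for $PGL_2$ on $\mathbb P^1$ over non-archimedean fields [KP]. To my knowledge, neither conjecture was known on any curve of genus at least 2, or for any group of rank at least 2.

The set of real $SL_n$-opers is known to be discrete, by Faltings [Fa] for $n=2$ and Dimakis–Wentworth [DW] in general.

### New results

**Theorem A.** *For all $F,G,X,S$ as above and all $u\in\mathcal H$, the integral $H_\lambda(x)u$ converges absolutely almost everywhere. Parts (1) and (2) of the Compactness Conjecture hold.*

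A *chart* is a smooth morphism $\pi:Y\to\mathcal B$ from a variety, possibly disconnected. Put
$$L_Y=K_Y^2\otimes\pi^*K_{\mathcal B}^{-1}=K_Y\otimes K_{Y/\mathcal B}.$$
Schwartz half-densities are represented by smooth compactly supported sections of $|L_Y|^{1/2}$ on $Y(F)$.

**Theorem B.** *In the same generality, let $\phi$ be a bounded measurable section of $|L_Y|^{1/2}$ with compact support. Then the fibre integral $\pi_*\phi$ converges absolutely almost everywhere and belongs to $\mathcal H$.*

Now take $F=\mathbb C$ and $G=PGL_n$. If $S=\emptyset$, the algebra $\mathcal D$ of quantum Hitchin Hamiltonians is the ring of functions on $SL_n$-opers [BD]. An oper $\chi$ is *real* if its monodromy is isomorphic to its complex conjugate. Write $\chi^*$ for the dual oper. Let $\mathcal E_\chi$ be the space of distributional half-densities $u$ on the stack $\mathcal B$ with
$$Du=\chi(D)u,\qquad \bar Du=\overline{\chi^*(D)}\,u\qquad(D\in\mathcal D).$$

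**Theorem C.** *Let $F=\mathbb C$ and $G=PGL_n$.*

1. *The whole Compactness Conjecture holds, for every $(X,S)$.*
2. *Let $S=\emptyset$. For every real oper $\chi$, the space $\mathcal E_\chi$ lies in $\mathcal H$ and has one basis vector on each of the $n$ components of $\mathcal B$. There is an orthogonal decomposition*
$$\mathcal H=\widehat{\bigoplus}_{\chi\ \mathrm{real}}\ \mathcal E_\chi .$$

Part (2) is the analytic Langlands correspondence for $PGL_n$ conjectured in [EFK2, §1.3]. Its proof uses results from geometric Langlands theory, stated in §7.2. I do not prove part (3) of the conjecture for other groups or fields, and I do not treat positive characteristic.

### Method

Theorem B follows from a discrepancy computation on a compactification of the diagonal of $\mathcal B$. The use of pairs of Borel reductions to study such compactifications comes from Drinfeld and Schieder [Sch], and our coordinates on these pairs come from [FKMM].

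We then prove a Harnack inequality for arbitrary positive half-densities. It uses the contraction near very unstable bundles of Drinfeld–Gaitsgory [DG], which was applied to Schwartz spaces in [BK2, BKP]. Both steps depend on $c>0$. Together they give a weighted $L^1$ space containing $\mathcal H$, on which a product of Hecke operators is compact.

## 2. Charts and Hecke correspondences

For $E\in\mathcal B$, let $\mathfrak a_E\subset\mathfrak g_E$ be the sheaf of infinitesimal automorphisms preserving the flags. The tangent complex at $E$ is $R\Gamma(\mathfrak a_E)[1]$. The stack $\mathcal B$ is finite étale over the corresponding stack for the adjoint group.

On each chart choose a smooth positive section $\nu$ of $|L_Y|^{1/2}$. A measurable half-density $u$ on $\mathcal B^\circ(F)$ then gives a density $u_Y=\pi^*u\cdot\nu$, defined almost everywhere on $Y(F)$.

**Lemma 1.** *Let $E\in\mathcal B(F)$ and let $\gamma:\mathbb G_m\to\operatorname{Aut}E$ be a possibly trivial homomorphism. There is a chart $(Y,y)$ at $E$ on which $\gamma$ acts by automorphisms over $\mathcal B$, with an equivariant étale map $(Y,y)\to(H^1(\mathfrak a_E),0)$. Every non-fixed point of $Y$ has automorphism group of smaller dimension than $\operatorname{Aut}E$.*

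*Proof.* Near $E$ write $\mathcal B=[R/GL_N]$ with $R$ smooth and quasi-projective. By Hilbert 90, $E$ lifts to $y\in R(F)$, and $\gamma$ is a cocharacter of its stabilizer. Take a $\gamma$-invariant affine neighbourhood of $y$ (Sumihiro), and eigenfunctions forming local coordinates. Set to zero a subset of them that restricts to coordinates on the orbit. After shrinking, this gives an invariant slice $Y$ transverse to all orbits.

At a non-fixed point, the vector field of $\gamma$ is nonzero and tangent both to $Y$ and to the orbit. That orbit therefore has dimension greater than $\operatorname{codim}Y=\dim GL_Ny$. ∎

We call such charts *minimal*. If $Y'$ is any chart at $E$, a local analytic section of $Y'\times_{\mathcal B}Y\to Y'$ gives a local analytic map $Y'(F)\to Y(F)$ over $\mathcal B$. By minimality it is a submersion. Hence local integral estimates do not depend on the chart.

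Let $\mathrm{Hk}$ be the stack of modifications of type $\lambda$ at $x$, with projections $p,q$ to $\mathcal B$. Fix a local coordinate at $x$. We use the following known facts.

**(H1)** There is a canonical isomorphism $K_{\mathrm{Hk}}^2\cong p^*K_{\mathcal B}\otimes q^*K_{\mathcal B}$, depending algebraically on $x$ ([BD], [EFK2, Thm 1.1]). It makes $q^*u$ a density along the fibres of $p$, and $H_\lambda(x)u:=p_*q^*u$.

**(H2)** These isomorphisms are compatible with inversion, with composition, and with modifications at distinct points ([BK1], [EFK2, §1.2]). So, on half-densities with values in $[0,\infty]$, the Hecke integrals commute and $H_\lambda(x)$ is adjoint to $H_{\lambda^*}(x)$.

**(H3)** The Schubert variety $\overline{Gr}^\lambda$ is normal and Gorenstein with canonical singularities, and (H1) extends over it [BK2, Thms 5.2, 5.3].

Take the functorial resolution [Ko] of the closure of $\mathrm{Hk}$. Over either projection, that closure is smooth-locally a product with a Schubert variety. So the resolution is smooth and projective over $\mathcal B$ under both projections, with geometrically irreducible fibres. The same holds for a fibre product $\mathcal Q$ of such resolutions, which computes a product $\Theta$ of Hecke operators.

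Given a chart $Y_0$, the variety $Y=Y_0\times_{\mathcal B,p}\mathcal Q$ is a chart via $q$, and $p:Y\to Y_0$ is smooth and projective. By (H3),
$$(\Theta u)_{Y_0}=p_*(w\,u_Y).\tag{1}$$
Here $w$ is a positive smooth function times the absolute value of a local equation of the effective discrepancy divisor. It is continuous, and it is smooth if $F=\mathbb C$.

## 3. Proof of Theorem B

### 3.1. Reduction to an order of vanishing

We may assume that $Y$ is affine and $L_Y$ has a generator. On $W=Y\times_{\mathcal B}Y$ we have
$$L_Y\boxtimes L_Y=(K_Y\boxtimes K_{Y/\mathcal B})\otimes(K_{Y/\mathcal B}\boxtimes K_Y)=K_W\otimes K_W.\tag{2}$$
The generator thus gives a nowhere vanishing section $\Phi$ of $K_W^2$. By Fubini, $\|\pi_*|\phi|\|^2$ is at most a constant times the integral of $|\Phi|^{1/2}$ over the part of $W(F)$ above $(\operatorname{supp}\phi)^2$.

Embed $W$ in a smooth variety $\overline W$, proper over $Y\times Y$, with simple normal crossing boundary. It suffices to prove
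$$\operatorname{ord}_D\Phi>-2\quad\text{for every boundary component }D.\tag{3}$$

This is a geometric statement. We work over $k=\bar F$ and may take $G$ adjoint. The order in (3) is unchanged if we replace the two copies of $Y$ by varieties smooth over them, and $D$ by a component of its preimage.

Let $\mathcal O$ be the local ring of $D$, with valuation $v$. We have two bundles on $X_{\mathcal O}$ and an isomorphism $\varphi$ between them over the fraction field. It does not extend over $\mathcal O$, because $D$ lies in the boundary.

Let $V\subset\Lambda^{\dim G/B}\mathfrak g$ be the irreducible representation of highest weight $2\rho$. Since $G$ is closed in $\operatorname{End}V$, the induced map $\varphi_V$ has a pole along the special fibre. Its determinant is 1. Define the valuation of a matrix as the least valuation of an entry. Then
$$v(\varphi_V(s))\le0\ \text{ for all }s\in X(k),\qquad v(\varphi_V(s_0))<0\ \text{ for some }s_0\in X(k).\tag{4}$$

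Choose $0\ne\omega\in H^0(K_X(S))$ and write $\operatorname{div}\omega+S=\sum m_s\,s$. This divisor is effective of degree $c>0$. Put $\Xi=S\cup\operatorname{supp}(\operatorname{div}\omega)\cup\{s_0\}$.

### 3.2. A logarithmic form on pairs of Borel reductions

Let $\mathcal P_0$ classify $B$-bundles whose induced $T$-bundle $\mathcal F$ is framed at a base point and satisfies $\deg\mathcal F^\alpha<-2g-|\Xi|$ for all positive roots $\alpha$. Each component is an iterated affine bundle over a proper variety $J$ of framed $T$-bundles. Write $\mathfrak n\subset\mathfrak b\subset\mathfrak g$ for the associated bundles, so $\mathfrak g/\mathfrak b=\mathfrak n^*$.

The degree bound gives $H^1(\mathfrak n^*(-A))=0$ for effective divisors $A$ of degree at most $|\Xi|$. Hence:

**(†)** The map $\mathcal P_0\to\mathrm{Bun}_G$ is smooth, and so is evaluation of the reduction at any set of at most $|\Xi|$ distinct points.

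The map $\mathcal P_0\to\mathrm{Bun}_G$ is surjective by [DS]. Adding flags at $S$ transverse to $\mathfrak b$ gives a smooth surjection $\mathcal P\to\mathcal B$.

Put $\mathsf d=\det R\Gamma$. Fix invariant volume forms on $J$ and $T$, and local coordinates at the points of $\Xi$. Serre duality and the form $\omega$ give
$$L_{\mathcal P_0}=\mathsf d(\mathfrak n)\,\mathsf d(\mathfrak n^*)^{-1}\cong\mathsf d(\mathfrak n)\,\mathsf d(\mathfrak n\otimes K_X)^{-1}\cong\bigotimes_s(\det\mathfrak n_s)^{-\operatorname{ord}_s\omega}.\tag{5}$$
Each point $s\in S$ contributes one further factor, the canonical bundle of the big cell. The unipotent group action identifies it with $(\det\mathfrak n_s)^{-1}$. Therefore
$$L_{\mathcal P}\cong\bigotimes_s(\det\mathfrak n_s)^{-m_s}.\tag{6}$$

A point of $Z=\mathcal P\times_{\mathcal B}\mathcal P$ carries two reductions $\mathfrak b,\mathfrak b'$. Let $\Delta$ be the determinant of the Killing pairing $\mathfrak n\otimes\mathfrak n'\to\mathcal O_X$. By (2) and (6),
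$$\Psi=\prod_s\Delta(s)^{m_s}$$
is a section of $K_Z^2$.

By (†) and generic smoothness, at a general point of $Z$ the reductions are transverse except at distinct points $x_a\notin\Xi$. At each $x_a$ they cross a single Schubert divisor transversally. Thus $\operatorname{div}\Delta=2\sum x_a$. Pass to the generically finite cover of $Z$ that orders the $x_a$.

**Lemma 2.** *Up to a nonzero constant, $\Psi=\Omega\otimes\Omega'$, where each of $\Omega,\Omega'$ has the form*
$$\Omega_J\wedge\bigwedge_a\omega(x_a)\wedge\bigwedge_i d\log f_i .$$
*Here the $f_i$ are rational functions, and $\Omega_J$ is pulled back from an invariant volume form on $J$.*

*Proof.* First omit the flags at $S$, keeping the same $\omega$. Set
$$R=\operatorname{coker}(\mathfrak n\to\mathfrak n'^*),\qquad R'=\operatorname{coker}(\mathfrak n'\to\mathfrak n^*).$$
Apart from the second framing, the deformations of the pair that fix $\mathcal F$ are given by
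$$R\Gamma([\mathfrak n\to\mathfrak g/\mathfrak b'])=\Gamma(R).$$
Likewise, those that fix $\mathcal F'$ are given by $\Gamma(R')$. The two factors in (2) are accordingly $\det\Gamma(R)^{-1}$ and $\det\Gamma(R')^{-1}$.

Apply the isomorphisms in (5) to the sequence $0\to\mathfrak n\to\mathfrak n'^*\to R\to0$. They are compatible with exact sequences, and Serre duality for a torsion sheaf is the residue pairing. Hence $\prod\Delta(s)^{\operatorname{ord}_s\omega}$ is, up to sign, the determinant of
$$\Gamma(R)\times\Gamma(R')\to k,\qquad(r,r')\mapsto\sum_a\operatorname{Res}_{x_a}\omega\,\langle r,r'\rangle.\tag{7}$$

We compute at $x_a$. The calculation takes place in the rank one subgroup of the simple root $\alpha$ labelling the divisor crossed there. Let $z$ be a local coordinate and put $\zeta=z-x_a$. Away from $x_a$, the pair of reductions reduces the bundle to $T$. The bundle is recovered from $\mathcal F$ by regluing with $\exp(y\zeta^{-1}e_\alpha)$, for some $y\ne0$.

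The Gauss decomposition in $SL_2$ shows that it is recovered from $\mathcal F'$ by regluing with $\exp(y'\zeta^{-1}e'_{-\alpha})$, where $y'=y^{-1}$ and $e'_{-\alpha}=\zeta^2e_{-\alpha}$. Thus
$$R_{x_a}=\zeta^{-2}k[[\zeta]]e_\alpha/k[[\zeta]]e_\alpha,\qquad R'_{x_a}=k[[\zeta]]e_{-\alpha}/\zeta^2k[[\zeta]]e_{-\alpha}.$$

With $\mathcal F$ fixed, the vectors $y\partial_y$ and $\partial_{x_a}$ are $y\zeta^{-1}e_\alpha$ and $y\zeta^{-2}e_\alpha$. With $\mathcal F'$ fixed, the vectors $y'\partial_{y'}$ and $\partial_{x_a}$ are $y^{-1}\zeta e_{-\alpha}$ and $y^{-1}e_{-\alpha}$. Write $\omega=h(z)dz$. The corresponding block of (7) is a constant multiple of
$$\begin{pmatrix}0&h(x_a)\\ h(x_a)&*\end{pmatrix}.$$
It contributes $(\omega(x_a)\wedge d\log y)\otimes(\omega(x_a)\wedge d\log y')$.

The coordinates $y,y'$ take values in $\mathbb G_m$-torsors over $J\times X$. Rational trivializations make them functions, and the top forms do not depend on these trivializations. The remaining framing contributes an invariant form on $T$, which is also a wedge of logarithmic differentials.

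Now restore the flags. The factor $\Delta(s)$, for $s\in S$, contributes the product of the invariant volume forms on two opposite big cells of $G/B$. This is a constant multiple of $\theta^2$, where $\theta$ has simple poles along the complements of both cells and no other zeros or poles.

In Lusztig's coordinates $x_{i_1}(t_1)\cdots x_{i_l}(t_l)B^-$, the form $\theta$ is a constant multiple of $\bigwedge d\log t_i$. Indeed, these coordinates form an affine chart of a Bott–Samelson resolution $b$. Its canonical class is $-\sum\partial_i-b^*D_+$, where $D_+$ is the complement of $BB^-/B^-$ and the boundary divisors $\partial_i$ are independent in the Picard group [BrK, §2.2]. So this is exactly the divisor of $b^*\theta$. On the chart it equals $-\sum\{t_i=0\}$. ∎

### 3.3. Proof of (3)

Replace both copies of $Y$ by $Y\times_{\mathcal B}\mathcal P$. Near the image of the generic point of $D$, choose relative étale coordinates $\xi_j$ over $\mathcal P\times\mathcal P$, and generators of the lines $\det\mathfrak n_s$ and $\det\mathfrak n'_s$. Then
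$$\Psi\otimes\Big(\bigwedge d\xi_j\Big)^2=\text{unit}\cdot\prod_s\Delta(s)^{m_s}\cdot\Phi.\tag{8}$$

Normalize in a finite extension that orders the $x_a$. This multiplies $\operatorname{ord}_D\Phi+2$ by the ramification index. By Lemma 2, the left side of (8) is a product of two wedges of 1-forms that are logarithmic along $D$. So its order is at least $-2$.

The function $\Delta(s)$ is a matrix coefficient of $\varphi_V(s)$ between two highest weight lines. By (†), for $s\in\Xi$ these lines are generic over the original residue field of $D$. Highest weight lines span $V$, so
$$v(\Delta(s))=v(\varphi_V(s))\le0\qquad(s\in\Xi).$$

Pick $s$ with $m_s>0$. If $v(\Delta(s))<0$, then (8) gives (3).

Otherwise $v(\Delta(s))=0$, while $v(\Delta(s_0))<0$ by (4). The leading coefficient of $\Delta$ along the special fibre then vanishes at $s$, so some $x_a$ specializes to $s$. Since $m_s>0$, in a coordinate $z$ centred at $s$ we have $\omega=z\,h_1(z)\,d\log z$ with $h_1$ regular. Thus $\omega(x_a)$ is a logarithmic form multiplied by a function vanishing on $D$. The left side of (8) then has order greater than $-2$, and (3) follows again. This proves Theorem B. ∎

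## 4. A Harnack inequality

We return to the field $F$. Stratify $\mathcal B$ by the Harder–Narasimhan type $\mu$ of the underlying bundle. Call an open finite union of strata *bounded*. Fix a bounded $\mathcal U$ containing all strata with $\langle\alpha_i,\mu\rangle\le c$ for every simple root $\alpha_i$.

**Lemma 3.** *If $\mathcal U'$ is bounded, some compact subset of a chart of $\mathcal U'$ represents every isomorphism class in $\mathcal U'(F)$.*

*Proof.* The assertion lifts along proper representable morphisms, so we may take $G$ adjoint and $S=\emptyset$.

First let $GL_N$ act linearly on a normed space, and put $m(e)=\inf_{h\in GL_N(F)}\|he\|$. We claim that $m$ is bounded on any set on which each invariant polynomial is bounded.

If not, take a sequence in this set with $m\to\infty$. Translate and rescale it to get vectors $e_i$ with norms bounded above and below, with $\|e_i\|\le2m(e_i)$, and with all homogeneous invariants of positive degree tending to zero. A limit point $e$ lies in the null cone. Since $m$ is upper semicontinuous, $m(e)>0$. This contradicts Kempf's theorem [Ke] that some cocharacter defined over $F$ sends $e$ to zero.

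For a split reductive group $M$, the stack of semistable $M$-bundles of fixed degree has the form $[R/GL_N]$, where $R$ has a projective good quotient [R, GS]. Cover the $F$-points of this quotient by finitely many compact subsets of affine open sets. The preimages of these open sets in $R$ are affine, so they embed as closed subsets of representations. By the claim, a compact subset of $R(F)$ meets every $GL_N(F)$-orbit.

Apply this to the Levi subgroups of the strata in $\mathcal U'$. Finitely many relatively compact open subsets of charts then cover all the associated graded bundles. They also cover the strata themselves. Indeed, the Harder–Narasimhan reduction of $E$ is defined over $F$, and it gives a family over $\mathbb A^1$ with fibre $\operatorname{gr}E$ at $0$ and $E$ elsewhere. ∎

**Lemma 4.** *Every $E\in\mathcal B(F)$ outside $\mathcal U$ has a minimal chart with a $\mathbb G_m$-action with the following properties.*

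* *The point $E$ has a polydisc neighbourhood $N=N^0\times N^+$ with $\dim N^+>0$. The action is trivial on $N^0$ and linear with positive weights on $N^+$.*
* *For a suitable $\nu$ there is $\eta>0$ such that every half-density $u$ satisfies*
$$t^*u_Y=|t|^\eta u_Y\quad\text{on }N,\qquad 0<|t|\le1.\tag{9}$$

*Proof.* We may take $G$ adjoint. Choose $i$ with $\langle\alpha_i,\mu\rangle>c$. Extend the Harder–Narasimhan reduction to the corresponding maximal parabolic $P=MU$. Grade $\mathfrak g$ by the cocharacter $\gamma=-\omega_i^\vee$, so that $\operatorname{Lie}U=\bigoplus_{j<0}\mathfrak g_j$.

For $j<0$, all Harder–Narasimhan slopes of the bundle associated with $\mathfrak g_j$ exceed $c$. Therefore
$$H^1(\mathfrak g_j(-S))=0,\qquad H^0(\mathfrak g_{-j})=0\qquad(j<0).\tag{10}$$
Filtering $U$ by vector groups, we see that the $P$-bundle reduces to $M$. We also see that global sections of the twisted group $U$ surject onto its sections over $S$.

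At $s\in S$, the intersection of the flag's Borel subgroup with $P$ contains a maximal torus defined over $F(s)$. This torus lies in a Levi subgroup of $P$, which is $U(F(s))$-conjugate to $M$. Hence we can choose the $M$-reduction so that $\gamma$ preserves all the flags. This gives $\gamma:\mathbb G_m\to\operatorname{Aut}E$ and a grading $\mathfrak a_E=\bigoplus\mathfrak a_j$.

Take the chart of Lemma 1. By (10), the weights on $H^1(\mathfrak a_E)$ are nonnegative, and those on $H^0(\mathfrak a_E)$ are nonpositive. The fibre of $L_Y^{-1}$ at $E$ is $\det H^1(\mathfrak a_E)\otimes\det H^0(\mathfrak a_E)$. Its weight is
$$2\eta:=-\sum_{j>0}j\big(\chi(\mathfrak a_j)+\chi(\mathfrak a_{-j})\big)=c\sum_{j>0}j\dim\mathfrak g_j>0.$$
Here we used Riemann–Roch, the duality of $\mathfrak g_j$ and $\mathfrak g_{-j}$, and the fact that a Borel subalgebra contains one root from each opposite pair.

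In particular, some weight on $H^1(\mathfrak a_E)$ is positive. Take $\nu=|\sigma|^{1/2}$, where $\sigma$ is an eigensection generating $L_Y$ near $E$. Since $\pi^*u$ is invariant, (9) follows. ∎

By Lemma 3, fix a chart $\pi_0:Y_0\to\mathcal U$ and a relatively compact open set $N_0\subset Y_0(F)$ representing all of $\mathcal U(F)$. Put
$$\|u\|_{\mathcal L}=\int_{N_0}|u_{Y_0}|,$$
and let $\mathcal L$ be the space of half-densities for which this is finite.

**Proposition 5.** *For every compact subset $C$ of a chart $Y$ there is a constant $A$ with $\int_C|u_Y|\le A\|u\|_{\mathcal L}$ for all $u$.*

*Proof.* It suffices to prove this near each point $E$, in any one chart. We use induction on $\dim\operatorname{Aut}E$. If $E\in\mathcal U$, use $Y_0$.

Otherwise take $N$ as in Lemma 4 and fix $t$ with $0<|t|<1$. The closure of $N\setminus tN$ is compact and contains no fixed point. By Lemma 1 and induction, the estimate holds on it. The fixed locus has measure zero, so (9) gives
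$$\int_N|u_Y|=\sum_{k\ge0}|t|^{k\eta}\int_{N\setminus tN}|u_Y|.\qquad∎$$

Call a closed subvariety $\Sigma$ of a chart $Y$ *thin* if it is nowhere dense in every geometric fibre of $Y\to\mathcal B$ over $\mathcal U$. No condition is imposed outside $\mathcal U$.

**Lemma 6.** *Let $\mathcal U'$ be an open substack of $\mathcal B$. Suppose each chart $Y$ of $\mathcal U'$ carries a positive Radon measure $\mu_Y$, and that:*

* *(a) for each smooth map $Y'\to Y$ of charts, $\mu_{Y'}$ locally has the same null sets as the product of $\mu_Y$ with Haar measure on the fibres;*
* *(b) in the charts of Lemma 4, the set $N^0\times\{0\}$ is null.*

*Then the points outside $\mathcal U$ form a null set, and every thin subvariety is null.*

*Proof.* The first assertion is local, and by (a) it does not depend on the chart. It follows by induction on $\dim\operatorname{Aut}E$, using (b) and Lemma 1.

For the second, we may now assume that $Y$ lies over $\mathcal U$. Let $p_1,p_2$ be the projections of $Y\times_{\mathcal B}Y$. If $\Sigma$ is thin, then $p_1^{-1}\Sigma$ has Haar measure zero in every fibre of $p_2$. So it is null by (a) and Fubini. The diagonal shows that $p_1$ is surjective on $F$-points, and (a) then shows that $\Sigma$ is null. ∎

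## 5. Proof of Theorem A

### 5.1. Boundedness

Put $f=\pi_{0*}(1_{N_0}\nu)$, so that $\|u\|_{\mathcal L}=\langle|u|,f\rangle$. By Lemma 4, $\mathcal B^\circ(F)\subset\mathcal U(F)$, so $f>0$ everywhere. By Theorem B, $\mathsf m=f^2$ is a finite measure. Division by $f$ identifies
$$\mathcal L=L^1(\mathsf m),\qquad\mathcal H=L^2(\mathsf m).$$

By (1) and Proposition 5, every Hecke integral converges absolutely almost everywhere on $\mathcal L$ and is bounded on $\mathcal L$. By (H2) and duality it is bounded on $L^\infty(\mathsf m)$. By Riesz–Thorin it is bounded on $\mathcal H$. Commutativity and the formula for adjoints follow from (H2), and they imply normality.

### 5.2. Compactness

Write $H=H_\lambda(x)$. Call elements of the cotangent space $H^0(K_X\otimes\mathfrak a_E^*)$ *Higgs fields*. Since $\mathcal U$ is of finite type, we can choose $r,j\ge1$ such that, for every geometric point $E$ of $\mathcal U$, the space of Higgs fields has dimension at most $j$, and no nonzero Higgs field vanishes to order $r$ at $x$. Let $\mathcal Q$ be the correspondence of §2 for
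$$\Theta=\big((H^*)^rH^r\big)^j.$$

**Lemma 7.** *For every geometric point $E$ of $\mathcal U$, the map $(p,q):\mathcal Q\to\mathcal B\times\mathcal B$ is smooth at some point of $q^{-1}(E)$.*

*Proof.* The tangent space to $\mathrm{Hk}$ at $(E',E'')$ is $H^1(\mathfrak a_{E'}\cap\mathfrak a_{E''})$. By Serre duality, the annihilator of its image in $H^1(\mathfrak a_{E'})\oplus H^1(\mathfrak a_{E''})$ consists of the Higgs fields regular in both bundles. Now compose these linear relations. We find that $(p,q)$ is smooth at a chain of modifications if no nonzero Higgs field is regular in every member of the chain.

Let $\vartheta\neq0$ be a Higgs field on $E$. It vanishes to order less than $r$ at $x$. Since $\mathfrak g$ is simple, we can trivialize $E$ near $x$ so that the leading coefficient of $\vartheta$ has nonzero components in both the highest and the lowest root space. Then $\vartheta$ acquires a pole after the modification $z^{\pm r\lambda}$, for either sign.

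Consider chains made of $j$ excursions, each going $r$ steps out from $E$ and returning along the same path. Each excursion can be chosen to lower the dimension of the space of common Higgs fields, until that space is zero. ∎

Let $Y=Y_0\times_{\mathcal B,p}\mathcal Q$ and $C=p^{-1}(\overline{N_0})$. Let $\Sigma\subset Y$ be the locus where $Y\to Y_0\times\mathcal B$ is not smooth. The fibres of $\mathcal Q\to\mathcal B$ are irreducible, so Lemma 7 shows that $\Sigma$ is thin. For a continuous function $\psi$ on $Y(F)$, put
$$\Theta_\psi u=p_*(\psi w\,u_Y)|_{N_0}.$$

*Away from $\Sigma$.* Near a point outside $\Sigma$, lift $q$ to an analytic map $\tilde q$ into a minimal chart $Y_1$. Then $(p,\tilde q)$ is a submersion. A partition of unity therefore gives:

**(‡)** If $\psi$ vanishes near $\Sigma\cap C$, then $\Theta_\psi$ is a finite sum of operators
$$u\mapsto\int\kappa(\,\cdot\,,y_1)\,u_{Y_1}(y_1)$$
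with continuous compactly supported kernels $\kappa$. The kernels are smooth if $\psi$ and $w$ are.

Such kernels are uniform limits of kernels of finite rank. By Proposition 5, $\Theta_\psi:\mathcal L\to L^1(N_0)$ is then compact.

*Near $\Sigma$.* Choose continuous compactly supported functions $\psi_k$, equal to 1 near $\Sigma\cap C$ and decreasing to its indicator function. We claim that $\|\Theta_{\psi_k}\|\to0$.

If not, there are $\delta>0$ and $u_k\ge0$ with $\|u_k\|_{\mathcal L}\le1$ and $\int\psi_k(u_k)_Y\ge\delta$ for all $k$. By Proposition 5, the $u_k$ have a vague limit along a nonprincipal ultrafilter on every chart. These limit measures are compatible with smooth pullback, so they satisfy (a). They also satisfy (9), which forces (b). But $\mu_Y(\Sigma\cap C)\ge\delta$, contradicting Lemma 6.

The space $\mathcal L$ embeds isometrically in $L^1(N_0)$. Hence $\Theta$ is compact on $\mathcal L=L^1(\mathsf m)$.

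We pass to $L^2$ by Krasnoselskii's argument. Let $e_k$ be conditional expectations onto finite partitions, converging strongly to the identity on $L^1(\mathsf m)$. Then $(1-e_k)\Theta$ tends to zero in norm on $L^1$ and stays bounded on $L^\infty$. By Riesz–Thorin it tends to zero in norm on $L^2$.

So $\Theta=(H^*H)^{rj}$ is compact on $\mathcal H$, and therefore $H$ is compact. This proves Theorem A. ∎

## 6. Eigendistributions are square integrable

From now on $F=\mathbb C$. A *distribution on $\mathcal B$* is a family of generalized sections of $|\pi^*K_{\mathcal B}|^{1/2}$ on all charts, compatible with smooth pullback. By Proposition 5, elements of $\mathcal L$ are distributions. Hecke operators act on distributions by (1), and (9) remains valid.

**Proposition 8.** *If a distribution $u$ on $\mathcal B$ satisfies $\Theta u=\tau u$ with $\tau\ne0$, then $u\in\mathcal H$.*

*Proof.* Let $\mathcal U'$ be any bounded open substack containing $\mathcal U$ and the image of $Y$. By Lemma 3, $u$ has order at most some fixed $k$ on all charts of $\mathcal U'$. Give the charts Riemannian metrics. For a relatively compact open set $N$ and $0<\epsilon\le1$, put
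$$m_\epsilon(N)=\sup\big\{|\langle u,\phi\nu\rangle|:\ \phi\in C_c^\infty(N),\ \ \epsilon^i\|\nabla^i\phi\|_\infty\le1\ \ (0\le i\le k)\big\}.$$
Bars on numerical values, here and on $\tau$ below, denote the usual modulus. The number $m_\epsilon(N)$ is finite, and it increases to the total variation of $u$ on $N$ as $\epsilon\to0$. It has three properties.

1. It is monotone in $N$ and superadditive on disjoint open sets. If $\overline N\subset\bigcup N_i$, then $m_\epsilon(N)\le(1+o(1))\sum m_\epsilon(N\cap N_i)$. This follows from a partition of unity and the Leibniz rule.
2. Changing the metric or $\nu$ changes $m_\epsilon$ by locally bounded factors independent of $\epsilon$. For a pullback along a projection with product metric, $m_\epsilon(N\times N')=(\operatorname{vol}N'+o(1))\,m_\epsilon(N)$. The upper bound comes from integrating along $N'$. The lower bound comes from multiplying by a fixed cutoff on $N'$.
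3. In Lemma 4, with the Euclidean metric, $m_\epsilon(tN)\le|t|^\eta m_\epsilon(N)$. This follows from (9), since composition with $t$ does not increase derivatives.

Put $a_\epsilon=m_\epsilon(N_0)$. We first show that $m_\epsilon(N)=O(a_\epsilon)$ for every $N$, by the induction of Proposition 5. Near points of $\mathcal U$, use property 2. At other points, properties 1 and 3 and the induction hypothesis give
$$m_\epsilon(N)\le(1+o(1))\,|t|^\eta m_\epsilon(N)+O(a_\epsilon),$$
and the first term on the right can be absorbed.

Suppose that $a_\epsilon\to\infty$. Take a limit $\bar m=\lim m_\epsilon/a_\epsilon$ along an ultrafilter, and put $\mu(K)=\inf_{N\supset K}\bar m(N)$ for compact $K$. By property 1, $\mu$ is monotone, subadditive and additive on disjoint compact sets. It is outer regular by definition, so it extends to a Radon measure on each chart.

Property 2 gives condition (a) of Lemma 6. Property 3, with $t\to0$, gives (b). Hence $\mu_Y(\Sigma\cap C)=0$.

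Let $O$ be a relatively compact neighbourhood of $\Sigma\cap C$. Choose $\psi\in C_c^\infty(O)$ with values in $[0,1]$, equal to 1 near $\Sigma\cap C$. On $N_0$ we have
$$\tau u_{Y_0}=\Theta_\psi u+\Theta_{1-\psi}u,$$
and the last term is smooth and bounded by (‡). Testing this identity gives
$$|\tau|\,a_\epsilon\le(A+o(1))\,m_\epsilon(O)+A_\psi .$$
Here $A$ depends only on $p$, $w$ and the metrics, and $A_\psi$ is independent of $\epsilon$. Dividing by $a_\epsilon$ gives $|\tau|\le A\,\bar m(O)$ for every $O$. This contradicts $\mu_Y(\Sigma\cap C)=0$.

So $a_\epsilon$ is bounded, and $u$ is a measure on every chart. Its total variation satisfies (a) and (b), so $\Sigma$ and the locus outside $\mathcal U$ are null for it. By (‡), $\tau u$ is then, on $N_0$, a limit in total variation of the continuous densities $\Theta_{1-\psi_k}u$. Hence $u$ is absolutely continuous on every chart, and $u\in\mathcal L$.

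Finally, $\Theta$ is compact on $\mathcal L$ and on its dense subspace $\mathcal H$. The two Riesz projections at $\tau$ agree on $\mathcal H$ and have finite rank. They therefore have the same range, and $u\in\mathcal H$. ∎

## 7. Proof of Theorem C

Let $G=PGL_n$. Write $H(x)=H_{\omega_1}(x)$ and $H^*(x)=H_{\omega_{n-1}}(x)$. The underlying correspondences are smooth projective families over $X\setminus S$. So these operators act on distributions, depend smoothly on $x$ in the weak sense, and commute. Commutation at equal points follows by continuity.

### 7.1. A Wronskian identity

**Lemma 9.** *In a local coordinate on $X\setminus S$, the operator*
$$\det\big(\partial_x^i\bar\partial_x^jH(x)\big)_{0\le i,j<n}$$
*acts on distributions as multiplication by a nowhere vanishing smooth function. The same holds for $H^*$.*

*Proof.* By the symmetry $E\mapsto E^\vee$, it suffices to treat modifications given by subsheaves of colength one. Work at the centre $0$ of a coordinate disc $U$. The determinant equals $\frac1{n!}\mathsf V[H(x_1)\cdots H(x_n)]$, where
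$$\mathsf V=\prod_{i<j}(\partial_i-\partial_j)(\bar\partial_i-\bar\partial_j)\Big|_{x_1=\dots=x_n=0}.$$

Let $Q$ be the manifold of subsheaves of $\mathcal O_U^n$ of colength $n$. Let $\widetilde Q$ be the manifold of chains of $n$ successive subsheaves of colength one. The map $\widetilde Q\to U^n$ is a proper submersion. Its relative canonical bundle is the pullback of
$$M=K_Q\otimes K_{\operatorname{Sym}^nU}^{-1},$$
because both $\widetilde Q\to Q$ and $U^n\to\operatorname{Sym}^nU$ have Jacobian $\prod(x_i-x_j)$ up to a unit. For a smooth section $\sigma$ of $|M|$, set
$$\Lambda(\sigma)=\mathsf V\int_{\widetilde Q_{x_1,\dots,x_n}}\sigma .$$

The subsheaves $(z-A)\mathcal O_U^n$, for matrices $A$ with spectrum in $U$, form an open subset of $Q$. Over it, $\widetilde Q$ is the Grothendieck–Springer resolution, and the integral is the normalized orbital integral on $\mathfrak{gl}_n(\mathbb C)$. Harish-Chandra's limit formula [HC] says that on this open set $\Lambda$ is a nonzero multiple of evaluation at $A=0$.

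The distribution $\Lambda$ is invariant under $\operatorname{Aut}(\mathcal O_U^n)$. It is supported on the subsheaves whose quotient is supported at $0$. Every orbit of such subsheaves contains $z\mathcal O_U^n$ in its closure. Hence $\Lambda$ is a nonzero multiple of evaluation at $z\mathcal O_U^n$ on all of $Q$.

Locally on a chart, trivialize the bundles over $U$. Then $H(x_1)\cdots H(x_n)u$ is the fibre integral of $q^*u$ times a weight on $\widetilde Q$. This weight is a power of the absolute value of a nowhere vanishing holomorphic section, and it is symmetric in the $x_i$ by (H2). Taking the norm of that section and applying Riemann's extension theorem, we see that the weight descends to a smooth positive weight on $Q$. Since $E(-x)\cong E$ as $PGL_n$-bundles, the formula for $\Lambda$ gives the lemma.

To justify this for a distribution $u$, use a partition of unity on the product of the chart with $Q$. Lift $q$ locally to a minimal chart, and approximate $u$ there by smooth sections. Both sides are continuous in $u$, because $q$ is a submersion on the family of chains, relative to $U^n$, and also on the section $E\mapsto E(-x)$. ∎

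If $u\in\mathcal H$ is killed by all $H(x)$, Lemma 9 gives $u=0$. With Theorem A, this proves Theorem C(1).

In particular, $\mathcal H$ is an orthogonal sum of finite-dimensional spaces $\mathcal H_\beta$ on which $H(x)=\beta(x)$ and $H^*(x)=\overline{\beta(x)}$. By Lemma 9,
$$\det(\partial^i\bar\partial^j\beta)_{0\le i,j<n}\ \text{ vanishes nowhere.}\tag{11}$$

### 7.2. Results used on opers

Let $S=\emptyset$ and fix $K_X^{1/2}$. An oper $\chi$ is a differential operator
$$P_\chi=\partial^n+\sum_{i\ge2}v_i\,\partial^{n-i}:\ K_X^{(1-n)/2}\to K_X^{(1+n)/2}.$$
The dual oper is $P_{\chi^*}=(-1)^nP_\chi^{\,t}$. Let $\hat P$ and $\hat P^*$ be the universal versions, with coefficients in $\mathcal D$. The coefficients $\hat v_i(x)$, for $x$ in any disc, generate $\mathcal D$.

**(O1)** Transposition acts on $\mathcal D$ by $\chi\mapsto\chi^*$ [EFK1, §4].

**(O2)** The algebras $\mathcal D$ and $\overline{\mathcal D}$ commute with Hecke operators on distributions; compare [EFK2, §1.3]. Indeed, by [BD], every element of $\mathcal D$ comes from the centre of the affine algebra at the critical level, at any chosen point $x'\ne x$. This algebra acts by first-order operators on bundles with level structure at $x'$. These operators preserve the correspondence at $x$ and the isomorphism (H1), which is local at $x$.

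**(O3)** Let $\phi$ be a smooth compactly supported half-density on $\mathcal B^\circ$. Suppose the relevant Hecke transforms of its support, for $x$ in a disc, stay in $\mathcal B^\circ$. Then
$$\hat P\,H(x)\phi=0,\qquad\hat P^*H^*(x)\phi=0,$$
and the complex conjugate equations hold. The first equation is the main theorem of [EFK2, §1.4], and the second is its image under $E\mapsto E^\vee$. The support condition is imposed there for all $x\in X$, but the identity and its proof are local on $X$. We need the local form only in genus 2.

**(O4)** Let $\Delta_\chi$ be the $D$-module on $\mathcal B$ defined by the equations $Du=\chi(D)u$, untwisted by $K_{\mathcal B}^{1/2}$. It is a holonomic Hecke eigensheaf with eigenvalue $\chi$ [BD]. It is regular [AGKRRV] and irreducible on each component [FR]; see [EFK2, Thm 1.12]. The local system of an oper is irreducible. By the geometric Langlands theorem [GLC], the Hecke eigensheaves for an irreducible local system form a category equivalent to complexes of vector spaces.

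### 7.3. Every eigenvalue comes from a real oper

By (O2) and Proposition 8, the algebras $\mathcal D$ and $\overline{\mathcal D}$ preserve each $\mathcal H_\beta$. For $u\in\mathcal H_\beta$ and $x\in X$, put
$$u_x=\partial^n\beta(x)\,u+\sum_{i\ge2}\partial^{n-i}\beta(x)\,\hat v_i(x)u\ \in\mathcal H_\beta .$$
Pair the second equation of (O3) with $u$ and use (O1). This shows that $u_x$ vanishes on the Zariski open set of bundles in $\mathcal B^\circ$ whose relevant modifications at $x$ all lie in $\mathcal B^\circ$.

This open set is nonempty. In a component of degree prime to $n$, the unstable locus has codimension at least $(n-1)(g-1)+1$. The stable bundles with extra automorphisms have codimension at least $n^2(g-1)/2$. Both numbers exceed the dimension $n-1$ of a Hecke fibre.

So $u_x$ vanishes almost everywhere on one component. The operators $H(y)$ permute the components cyclically, and $\beta\not\equiv0$. Hence $u_x=0$.

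Apply $\bar\partial_x^j$ for $0\le j<n$ to this identity, and invert the matrix in (11). It follows that each $\hat v_i(x)$ acts on $\mathcal H_\beta$ by a scalar. Thus $\mathcal D$ acts through an oper $\chi$, and $P_\chi\beta=0$.

The other equations in (O3) are treated in the same way. They give $P_{\chi^*}\bar\beta=0$. They also show that $\overline{\mathcal D}$ acts through $\overline{\chi'}$, for an oper $\chi'$ with $P_{\chi'}\bar\beta=0$. By (11), $\chi'=\chi^*$. Therefore $\mathcal H_\beta\subset\mathcal E_\chi$.

Locally we can now write $\beta=\sum b_{ij}\,s_i\,\overline{s_j^*}$, where the $s_i$ and $s_j^*$ are bases of solutions of $P_\chi$ and $P_{\chi^*}$. By (11), the constant matrix $(b_{ij})$ is invertible. Since $\beta$ is single-valued, this matrix identifies the local system of $\chi$ with its complex conjugate. So $\chi$ is real.

### 7.4. Every real oper occurs

Let $\chi$ be real. Elements of $\mathcal E_\chi$ are the same as sesquilinear pairings of $\Delta_\chi$ with $\Delta_{\chi^*}$ that take values in distributions. By Kashiwara's theorem on regular holonomic modules [Ka], applied on charts, they are the same as morphisms of perverse sheaves
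$$\mathrm{DR}\,\Delta_\chi\longrightarrow\overline{\mathbb D\,\mathrm{DR}\,\Delta_{\chi^*}} .$$

Verdier duality dualizes Hecke eigenvalues, and complex conjugation conjugates them. The target is therefore a Hecke eigensheaf with eigenvalue $\bar\chi\cong\chi$. Both sides are irreducible on each component, so by (O4) they are isomorphic. Hence $\mathcal E_\chi$ has exactly one basis vector on each component.

By (O2), the commuting operators $H(x)$ and $H^*(x)$ preserve this finite-dimensional space. Let $u$ be a joint eigenvector. By Lemma 9, neither of its two smooth eigenvalue functions vanishes on an open set. So there is a point $x$ at which both are nonzero. The operator $\Theta$ formed at $x$ has a nonzero eigenvalue on $u$, and Proposition 8 gives $u\in\mathcal H$.

Since $H(x)$ permutes the components cyclically, $u$ is nonzero on each of them. Its restrictions to the components span $\mathcal E_\chi$, so $\mathcal E_\chi\subset\mathcal H$.

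By §7.3, $\mathcal E_\chi$ is the sum of those $\mathcal H_\beta$ whose oper is $\chi$. The spaces $\mathcal E_\chi$ are therefore mutually orthogonal and span a dense subspace of $\mathcal H$. This proves Theorem C. ∎
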